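\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
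\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}

\begin{document}

\title[The smallest weakly functorial big Cohen-Macaulay closure]{The Brian\c{c}on-Skoda theorem and the smallest weakly functorial big Cohen-Macaulay closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rodr\'iguez-Villalobos and Schwede showed that a weakly functorial choice of big Cohen-Macaulay algebras $R\mapsto B_R$ forces the containment $\overline{J^{n+\lambda-1}}\subseteq J^\lambda B_R$. We determine all the containments that weak functoriality forces. For excellent domains of any characteristic, we construct weakly functorial big Cohen-Macaulay algebras $U_R$ whose closure $I\mapsto IU_R\cap R$ is contained in that of every other weakly functorial choice. In characteristic zero the construction does not use reduction modulo $p$. We also show that $R\to B_R$ factors through $\RG(Y,\cO_Y)$ as a map of derived commutative algebras for every proper surjective $Y\to\Spec R$, which answers a question of Schwede.
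\end{abstract}
\maketitle

\section{Introduction}

An ideal $J$ with $n$ generators in a regular ring satisfies
\[
\overline{J^{n+\lambda-1}}\subseteq J^{\lambda}
\]
for all $\lambda\geq 1$. This is the Brian\c{c}on-Skoda theorem \cite{SB74,LS81}, see also \cite{LT81}. In singular rings the containment survives once $J^\lambda$ is replaced by a suitable closure, such as tight or plus closure in characteristic $p>0$ \cite{HH90,HH95}, or extended plus closure in mixed characteristic \cite{Hei01}.

Rodr\'iguez-Villalobos and Schwede found a common source for results of this kind. Let $R$ be an excellent local domain. Suppose that balanced big Cohen-Macaulay (BCM) algebras $B_S$ have been chosen weakly functorially on a certain category $\cD_R$ of local domains over $R$ (Definition \ref{def.assignment}). The main theorem of \cite{RS24} is that
\begin{equation}\label{eq.BS}
\overline{J^{n+\lambda-1}}\subseteq J^{\lambda}B_R\cap R. \tag{$*$}
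\end{equation}

Two later papers go further. Ma, McDonald, R.G.\ and Schwede \cite{MMRS26} proved a derived Brian\c{c}on-Skoda theorem. It gives \eqref{eq.BS} for any algebra $B$ such that $R\to B$ factors through $\RG(Y,\cO_Y)$ in the derived category $D(R)$ for all blowups $Y$, for instance for $B=R$ pseudo-rational. Schwede \cite{Sch26} then proved that weak functoriality forces such factorizations. He ended by asking whether they can be made factorizations of derived commutative algebras.

The exponent in \eqref{eq.BS} cannot be lowered, as $J=(x_1^n,\dots,x_n^n)$ in a power series ring shows. So we ask instead for the largest ideal that can be written on the left of \eqref{eq.BS}. This article finds that ideal, with $J^\lambda$ replaced by an arbitrary ideal $I$. To each Noetherian domain $S$ we attach an algebra $U_S$ over the absolute integral closure $S^+$, by killing the higher cohomology of the alterations of $\Spec S$ (Definition \ref{def.U}). We write
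\[
I^{u}=IU_S\cap S.
\]

\begin{mainthm}[Theorems \ref{thm.exist} and \ref{thm.minimal}, Corollary \ref{cor.main}]
Every homomorphism $S\to S'$ of Noetherian domains extends to a ring map $U_S\to U_{S'}$. If $S$ is excellent, then $(U_S)_\fp$ is a BCM $S_\fp$-algebra for every prime $\fp$.

Suppose $R$ is any Noetherian local domain and $S\mapsto B_S$ is any weakly functorial BCM assignment on $\cD_R$.
\begin{enumerate}[\rm(a)]
\item Every finitely generated $R$-subalgebra of $U_R$ has an $R$-algebra map to $B_R$. In particular, for every ideal $I\subseteq R$,
\[
I^u\subseteq IB_R\cap R.
\]
\item If $J\subseteq R$ has $n$ generators and $\lambda\geq1$, then $\overline{J^{n+\lambda-1}}\subseteq (J^\lambda)^u$. More precisely, for both $B=U_R$ and $B=B_R$,
\[
\overline{J^{n+\lambda-1}}\subseteq J^{\lambda}\,(JB:_B\overline{J}).
\]
\item If $R$ is excellent, then {\rm(a)} is optimal: the assignment $S\mapsto U_S$ gives equality for all $I$ at once.
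\end{enumerate}
\end{mainthm}

Part (a) says more than any factorization in $D(R)$ can. In Example \ref{ex.rational}, the map $R\to\RG(Y,\cO_Y)$ splits for every proper surjective $Y\to\Spec R$, and yet $I^u\neq I$ for some $I$. What is missing in $D(R)$ is the multiplication on $\RG(Y,\cO_Y)$, and weak functoriality sees it.

\begin{thmA}[Theorem \ref{thm.A}]
Let $R$ and $S\mapsto B_S$ be as in the Main Theorem, and let $Y\to\Spec R$ be proper and surjective. Then there is a factorization
\[
R\to\RG(Y,\cO_Y)\to B_R
\]
by maps of derived commutative $R$-algebras.
\end{thmA}

This answers Schwede's question. The proof also covers the reduced, not necessarily local, rings considered in \cite{Sch26}, see Remark \ref{rem.reduced}.

In characteristic $p>0$ we have $U_S=S^+$. Thus $I\mapsto I^u$ extends plus closure to all characteristics, and it keeps the main properties of plus closure.

\begin{cor*}[Corollary \ref{cor.closure}]
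On excellent domains, $I\mapsto I^u$ is a closure operation that is persistent under all ring maps, captures colons, is trivial on regular rings, has the Brian\c{c}on-Skoda property, and commutes with localization.
\end{cor*}

Weakly functorial BCM algebras were constructed earlier in \cite{HH92,HH95,And20,Bha20}, among other places, and at primes of positive residue characteristic we rely on \cite{HH92,Bha12,Bha20}. In equal characteristic zero we need only resolution of singularities and Grauert-Riemenschneider vanishing. We know of no earlier construction of BCM algebras in that case which avoids reduction to positive or mixed characteristic. Resolutions were used to construct Cohen-Macaulay \emph{complexes} in \cite{Rob80,IMSW21}, and closure operations in \cite{EMRS25}. For one fixed ring, a smallest BCM algebra closure was obtained by R.G.\ \cite{RG18}. That closure involves no functoriality, and it is trivial on Cohen-Macaulay rings.

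\subsection{An outline of the proof}
The idea of applying weak functoriality to the projection from a Rees algebra onto $R$ comes from \cite{Ma18,HM18,RS24,Sch26}. We apply it to an infinite tower of cones, over $Y\times\mathbb{P}^{r-1}$ for $r\geq1$. The vertex has codimension at least $r$, so removing it from the spectrum of a BCM algebra does not change cohomology in low degrees. What remains maps to $Y$, and Theorem A follows by passing to the limit. A refinement of the argument of \cite{MMRS26} then gives the Brian\c{c}on-Skoda containment (Proposition \ref{prop.BS}).

To construct $U_S$, we start from the colimit of the $\RG(Y,\cO_Y)$ over all alterations, which is a Cohen-Macaulay complex by known vanishing theorems. We adjoin variables to kill its higher cohomology. The variables have nonnegative cohomological degree, so no depth is lost (Lemma \ref{lem.cells}). A finitely generated subalgebra of the result involves only one alteration and finitely many variables, so one sufficiently large cone accounts for it (Theorem \ref{thm.minimal}).

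\section{Background and preliminaries}

\begin{definition}
An algebra $B$ over a Noetherian local ring $(S,\fm)$ is \emph{BCM} if $\fm B\neq B$ and each system of parameters of $S$ is a regular sequence on $B$. A complex $C$ over a Noetherian ring is \emph{cohomologically CM} if $H^i_\fp(C_\fp)=0$ for all primes $\fp$ and all $i<\hgt\fp$.
\end{definition}

\begin{definition}[\cite{RS24}]\label{def.assignment}
Let $R$ be a Noetherian local domain. The objects of $\cD_R$ are the local domains $S$, essentially of finite type over $R$, with $R\to S$ local and injective. The morphisms are the surjective $R$-algebra maps. A \emph{weakly functorial BCM assignment} on $\cD_R$ is a choice of BCM $S$-algebras $B_S$ such that every morphism $S\to S'$ extends to some ring map $B_S\to B_{S'}$.
\end{definition}

\begin{lemma}\label{lem.known}
Let $S$ be a Noetherian local domain.
\begin{enumerate}[\rm(a)]
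\item \cite[Lemma 2.2]{RS24} If $B$ is BCM and $\fa$ is a proper ideal, then $H^i_\fa(B)=0$ for $i<\hgt\fa$.
\item \cite[Corollary 2.8]{Bha20} If $S$ is catenary, and $B$ is a cohomologically CM $S$-algebra with $\fm B\neq B$, then $B$ is BCM.
\end{enumerate}
\end{lemma}

Here are the vanishing theorems we use.

\begin{theorem}\label{thm.inputs}
Let $S$ be a Noetherian domain, $p$ a prime number, and $Y\to\Spec S$ a proper surjective map with $Y$ integral.
\begin{enumerate}[\rm(a)]
\item \cite[Theorem 1.5]{Bha12} If $p=0$ in $S$, there is a finite surjective $Y'\to Y$ such that $H^i(Y,\cO_Y)\to H^i(Y',\cO_{Y'})$ is zero for all $i>0$.
\item \cite[Theorem 3.1]{Bha20} If $p\neq0$ in $S$, there is a finite surjective $Y'\to Y$ such that $\RG(Y,\cO_Y/p)\to\RG(Y',\cO_{Y'}/p)$ factors through $H^0(Y',\cO_{Y'})/p$.
\item \cite{HH92,Bha20}, \cite[Corollary 2.10]{BMP20} If $S$ is excellent and local of residue characteristic $p$, then the $p$-adic completion $\widehat{S^+}$ is BCM. (It equals $S^+$ if $p=0$ in $S$.)
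\item \cite[Theorem B]{Mur21} If $S\supseteq\bQ$ is complete local, and $Y$ is regular and generically finite over $S$, then $H^i(Y,\omega_Y)=0$ for $i>0$. Dually, $H^i_\fm(\RG(Y,\cO_Y))=0$ for $i<\dim S$.
\end{enumerate}
\end{theorem}

In (a) and (b) we may take $Y'$ integral, by passing to a component that dominates $Y$.

We model derived commutative algebras by cosimplicial commutative algebras. For a cosimplicial abelian group $C$, write $NC$ for its normalized cochain complex. Cohomology, local cohomology and quasi-isomorphisms all refer to $NC$. We call $C$ \emph{acyclic} if $H^i(C)=0$ for $i>0$. An ordinary algebra $D$ is viewed as a constant cosimplicial algebra, and a map $D\to C$ is then the same as an algebra map $D\to H^0(C)$.

For a scheme $X$, let $G(X)$ be the global sections of the cosimplicial Godement resolution of $\cO_X$ \cite{God58}. It is a cosimplicial $\Gamma(X,\cO_X)$-algebra, it is contravariantly functorial in $X$, and it represents $\RG(X,\cO_X)$. By a \emph{map of derived commutative $R$-algebras} we mean a zigzag of maps of cosimplicial $R$-algebras in which the backward arrows are quasi-isomorphisms. Totalization turns such a zigzag into a map of $E_\infty$-algebras, and likewise into a map of derived commutative rings in the $\infty$-categorical sense.

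Finally, a tower $\cdots\to C_1\to C_0$ of cosimplicial $R$-algebras has a functorial homotopy limit. This is the diagonal of its cosimplicial replacement \cite[Chapter XI]{BK72}, with $q$th term $\prod_{r_0\geq\dots\geq r_q}C_{r_q}^q$. There are maps of cosimplicial $R$-algebras $\varprojlim C_r\to\holim C_r\to C_0$, and natural exact sequences
\begin{equation}\label{eq.milnor}
0\to{\varprojlim}^1H^{i-1}(C_r)\to H^i(\holim C_r)\to\varprojlim H^i(C_r)\to0.
\end{equation}

\section{The main result for a single proper map}

Let $(R,\fm)$ be a Noetherian local domain and let $Y$ be an integral projective $R$-scheme dominating $\Spec R$. Write $Y=\Proj T$, where $T$ is a graded domain with $T_0=R$, finitely generated by elements of degree one. For $r\geq0$, set
\[
T^{[r]}=\bigoplus_{k\geq0}T_k\otimes_RR[s_1,\dots,s_r]_k\subseteq T[s_1,\dots,s_r].
\]
This is a domain, generated over $R$ by the $T_1s_j$. Let $S_r$ be its localization at the homogeneous maximal ideal, and let $\fa_r\subseteq S_r$ be the ideal generated by the $T_1s_j$. Setting the last variable equal to zero gives a tower in $\cD_R$,
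\[
\cdots\twoheadrightarrow S_2\twoheadrightarrow S_1\twoheadrightarrow S_0=R,
\]
in which $\fa_{r+1}$ maps onto $\fa_r$.

The scheme $V_r=\Spec S_r\setminus V(\fa_r)$ has an $R$-morphism to $Y$. On the open set where $ts_j$ is invertible, for $t\in T_1$, it is given by $t'/t\mapsto t's_j/ts_j$. This formula shows that $V_r\to V_{r+1}$ is a morphism over $Y$.

\begin{lemma}\label{lem.cone}
Let $B$ be a BCM $S_r$-algebra and let $W=\Spec B\setminus V(\fa_rB)$, a scheme over $V_r$ and hence over $Y$. Then $B\to G(W)$ is an isomorphism on $H^i$ for $i\leq r-2$.
\end{lemma}
\begin{proof}
The kernels of $S_r\to S_j$ for $j=r,r-1,\dots,0$ form a strictly increasing chain of primes ending in $\fa_r$. So $\hgt\fa_r\geq r$, and $H^i_{\fa_r}(B)=0$ for $i<r$ by Lemma \ref{lem.known}(a). Now use the triangle $\RG_{\fa_r}(B)\to B\to\RG(W,\cO_W)$.
\end{proof}

\begin{theorem}\label{thm.A}
Suppose $R$ is a Noetherian local domain, $S\mapsto B_S$ is a weakly functorial BCM assignment on $\cD_R$, and $Y\to\Spec R$ is proper and surjective. Then there is a map of derived commutative $R$-algebras $\RG(Y,\cO_Y)\to B_R$.
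\end{theorem}
\begin{proof}
We may replace $Y$ by any $R$-scheme that maps to it. By Chow's lemma we may thus assume that $Y$ is integral, projective and dominant over $R$. Form the tower $(S_r)$ and put $B_r=B_{S_r}$. Weak functoriality provides ring maps $B_{r+1}\to B_r$ extending $S_{r+1}\to S_r$.

Let $W_r=\Spec B_r\setminus V(\fa_rB_r)$. Since $\fa_{r+1}B_r=\fa_rB_r$, we get morphisms $W_r\to W_{r+1}$. They lie over $V_r\to V_{r+1}$, so they are morphisms over $Y$. Hence we have a map $G(Y)\to\varprojlim G(W_r)$ and a map of towers $(B_r)\to(G(W_r))$. These give maps of cosimplicial $R$-algebras
\[
G(Y)\longrightarrow\holim_r G(W_r)\xleftarrow{\ \beta\ }\holim_r B_r\longrightarrow B_0=B_R.
\]
For fixed $i$, the map $H^i(B_r)\to H^i(G(W_r))$ is an isomorphism for all $r\geq i+2$, by Lemma \ref{lem.cone}. The functors $\varprojlim$ and ${\varprojlim}^1$ depend only on the tail of a tower. So $\beta$ is a quasi-isomorphism by \eqref{eq.milnor}.
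\end{proof}

\begin{remark}\label{rem.reduced}
In \cite{Sch26}, $R$ is reduced, universally catenary and locally equidimensional, and $Y\to\Spec R$ is proper and birational. The assignment is defined on rings of the same kind, and its values are only required to be cohomologically CM. The proof above works in that setting too.

Indeed, we may assume $T=R[It]$ with $I$ of positive height. Take $S_r=R[Is_1,\dots,Is_r]$, without localizing. This ring is reduced, and its quotients by minimal primes are the corresponding rings for the components of $\Spec R$. So $\hgt\fa_r\geq r$, and $S_r$ is locally equidimensional by the dimension formula. It remains to check Lemma \ref{lem.known}(a) for cohomologically CM $B$. If $i$ is least with $H^i_\fa(B)\neq0$ and $\fp$ is an associated prime of this module, then $H^i_\fp(B_\fp)=H^0_\fp(H^i_\fa(B)_\fp)\neq0$. Hence $i\geq\hgt\fp\geq\hgt\fa$.
\end{remark}

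\subsection{Brian\c{c}on-Skoda with coefficients}

Without the factor $(JB:_B\overline J)$, the next result is a consequence of \cite{MMRS26}, and the subcomplex $\cF^k$ below is taken from there. We obtain the extra factor by comparing two consecutive values of $k$. For regular rings, stronger results with coefficients appear in \cite{Lip94,AH96}.

\begin{proposition}\label{prop.BS}
Let $S$ be a Noetherian domain and $B$ an $S$-algebra. Suppose that $S\to B$ factors in $D(S)$ through $\RG(Y,\cO_Y)$ for every blowup $Y$ of a nonzero ideal. Then for $J=(f_1,\dots,f_n)\subseteq S$ and $\lambda\geq1$,
\[
\overline{J^{n+\lambda-1}}\subseteq J^\lambda\,(JB:_B\overline J).
\]
\end{proposition}
\begin{proof}
Assume $J\neq0$, and let $Y$ be the blowup of $\overline J\cdot\overline{J^{n+\lambda-1}}$. An invertible ideal has no proper reduction. So $L=J\cO_Y=\overline J\cO_Y$ is invertible, and $\overline{J^{n+\lambda-1}}\cO_Y=L^{n+\lambda-1}$.

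Let $\Lambda=\bZ[x_1,\dots,x_n]$ map to $S$ by $x_i\mapsto f_i$, and let $\fx=(x_1,\dots,x_n)$. For $k\geq1$, the ideal $\fx^k$ has a graded free resolution $F^k$ of length $n-1$, in which $F^k_i$ is a sum of copies of $\Lambda(-k-i)$ \cite{BE75}. Twist $F^k\to\Lambda$ by $n+k-1$ and sheafify, to obtain a bounded exact complex of vector bundles on $\mathbb P^{n-1}_\bZ$. Pull it back along the map $Y\to\mathbb P^{n-1}_\bZ$ defined by the $f_i$. The result is a resolution $\cF^k\to L^{n+k-1}$ with
\[
\cF^k_i=L^{n-1-i}\cdot(F^k_i\otimes_\Lambda\cO_Y).
\]
As $i\leq n-1$, this is a subcomplex of $F^k\otimes_\Lambda\cO_Y$. Fixing one factorization of $S\to B$, we get $S$-linear maps
\[
\rho_k\colon H^0(Y,L^{n+k-1})\cong H^0(Y,\cF^k)\to H^0\big(F^k\otimes_\Lambda\RG(Y,\cO_Y)\big)\to H^0(F^k\otimes_\Lambda B)=\fx^k\otimes_\Lambda B.
\]

Let $h\in\overline{J^{n+\lambda-1}}$ and write $\rho_\lambda(h)=\sum_{|\alpha|=\lambda}x^\alpha\otimes b_\alpha$. Applying the augmentation $F^\lambda\to\Lambda$ shows that $h=\sum f^\alpha b_\alpha$ in $B$. We must show that $gb_\alpha\in JB$ for every $g\in\overline J$.

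Lift the inclusion $\fx^{\lambda+1}\subseteq\fx^\lambda$ to a chain map $F^{\lambda+1}\to F^\lambda$. It carries $\cF^{\lambda+1}$ into $\cF^\lambda$, compatibly with $L^{n+\lambda}\subseteq L^{n+\lambda-1}$. Now $gh\in H^0(Y,L^{n+\lambda})$, so $g\rho_\lambda(h)=\rho_\lambda(gh)$ is the image of $\rho_{\lambda+1}(gh)\in\fx^{\lambda+1}\otimes_\Lambda B$. Therefore $g\rho_\lambda(h)$ vanishes in $(\fx^\lambda/\fx^{\lambda+1})\otimes_\Lambda B=\bigoplus_{|\alpha|=\lambda}B/JB$, as required.
\end{proof}

\section{The general case, all alterations at once}

\subsection{Killing cohomology}

Adjoining variables to kill cocycles is a standard construction; for cosimplicial algebras see \cite{Toe06}. We need to know its effect on depth.

We use the Dold-Kan correspondence to define two cosimplicial abelian groups. Let $\bS^m$ correspond to $\bZ$ placed in degree $m\geq0$. For $m\geq1$, let $\bD^m$ correspond to $\bZ\xrightarrow{1}\bZ$ placed in degrees $m-1$ and $m$. There is an exact sequence
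\begin{equation}\label{eq.disk}
0\to\bS^m\to\bD^m\to\bS^{m-1}\to0,
\end{equation}
whose terms are free abelian groups in each cosimplicial degree. A map $\bS^m\to C$ is a cocycle $z\in N^mC$, and an extension of it to $\bD^m$ is an element $w\in N^{m-1}C$ with $dw=z$. For a cosimplicial $S$-algebra $C$ and a cocycle $z$ of degree $m\geq1$, define termwise
\[
C\langle z\rangle=C\otimes_{\Sym_\bZ\bS^m}\Sym_\bZ\bD^m.
\]
The cocycle $z$ becomes a coboundary in $C\langle z\rangle$. A \emph{cell extension} is a possibly transfinite composition of maps $C\to C\langle z\rangle$, with colimits taken at limit ordinals.

Every $C$ has an acyclic cell extension. Namely, choose a cocycle in each nonzero class of positive degree and kill these one after another. Repeat this countably many times and take the colimit. If $C$ is already acyclic, this procedure returns $C$.

\begin{lemma}\label{lem.cells}
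Let $S$ be Noetherian, let $C\to C'$ be a cell extension of cosimplicial $S$-algebras, and let $\phi\colon C\to E$ be a map of cosimplicial $S$-algebras.
\begin{enumerate}[\rm(a)]
\item If $z$ has degree $m$ and $H^m(E)=0$, then $\phi$ extends to $C\langle z\rangle$. If $E$ is acyclic, then $\phi$ extends to $C'$.
\item If $C$ is cohomologically CM, then so is $C'$, and $H^{\hgt\fp}_\fp(C_\fp)\to H^{\hgt\fp}_\fp(C'_\fp)$ is injective for all $\fp$.
\item If $\phi$ is a quasi-isomorphism, then so is $C'\to C'\otimes_CE$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cohomology and local cohomology commute with filtered colimits. So by transfinite induction we may assume $C'=C\langle z\rangle$, with $z$ of degree $m$. Extending $\phi$ amounts to writing $\phi(z)$ as a coboundary, which proves (a).

Filter $C'$ by the images $C'_{\leq j}$ of $C\otimes_\bZ\Sym^{\leq j}\bD^m$. In each cosimplicial degree \eqref{eq.disk} splits, so that $C'$ is a polynomial ring over $C$ with its degree filtration. Hence the filtration is exhaustive, $C'_{\leq0}=C$, and
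\[
C'_{\leq j}/C'_{\leq j-1}\cong C\otimes_\bZ\Sym^j\bS^{m-1}.
\]
By the Eilenberg-Zilber theorem, the complex of this quotient is naturally homotopy equivalent to $NC\otimes_\bZ Q$. Here $Q=N\Sym^j\bS^{m-1}$ is a complex of free abelian groups in degrees $\geq0$. Tensoring with $Q$ preserves quasi-isomorphisms, which proves (c).

For (b), compute local cohomology with a \v{C}ech complex. This gives a first quadrant spectral sequence
\[
E_1^{a,b}=H^b_\fp(C_\fp)\otimes_\bZ Q^a\Longrightarrow H^{a+b}_\fp\big((NC\otimes_\bZ Q)_\fp\big).
\]
Its nonzero terms have $a\geq0$ and $b\geq\hgt\fp$. So each graded piece is cohomologically CM, and then so are $C'$ and $C'/C$. The injectivity follows from the long exact sequence.
\end{proof}

\subsection{The algebra $U_S$}

Let $S$ be a Noetherian domain, and fix an algebraic closure $\overline K$ of its fraction field. Let $\Alt(S)$ be the category of integral projective $S$-schemes $Y$ equipped with an $S$-morphism $y\colon\Spec\overline K\to Y$ onto the generic point. Morphisms are $S$-morphisms that respect the points $y$, so there is at most one from one object to another. Two objects $Y_1,Y_2$ are both dominated by the reduced closure of the image of $(y_1,y_2)$ in $Y_1\times_SY_2$. We can therefore form the filtered colimit of cosimplicial $S$-algebras
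\[
A_S=\varinjlim_{Y\in\Alt(S)}G(Y).
\]
It satisfies $H^0(A_S)=S^+$.

If $\Sigma\subseteq S\setminus\{0\}$ is multiplicative, every object of $\Alt(\Sigma^{-1}S)$ comes from $\Alt(S)$, as one sees by taking its closure in projective space. Thus we have a quasi-isomorphism
\begin{equation}\label{eq.localize}
\Sigma^{-1}A_S\to A_{\Sigma^{-1}S}.
\end{equation}

\begin{definition}\label{def.U}
Let $A_S\to C_S$ be an acyclic cell extension, constructed as above. Set $U_S=H^0(C_S)$, and $I^u=IU_S\cap S$ for an ideal $I\subseteq S$.
\end{definition}

By Lemma \ref{lem.cells}(a), any two choices of $U_S$ map to each other as $S$-algebras, so $I^u$ does not depend on the choices. If $S$ has characteristic $p>0$, then $A_S$ is acyclic by Theorem \ref{thm.inputs}(a), and $U_S=S^+$. If $S$ is a field, then every $Y$ is affine, and $U_S=\overline K$.

The next lemma only collects the known vanishing theorems.

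\begin{lemma}\label{lem.ACM}
If $S$ is an excellent domain, then $A_S$ is cohomologically CM.
\end{lemma}
\begin{proof}
By \eqref{eq.localize} we may assume that $(S,\fm)$ is local of dimension $d$. We must show that $H^i_\fm(A_S)=0$ for $i<d$. In characteristic $p>0$ we have $A_S\simeq S^+$, and Theorem \ref{thm.inputs}(c) applies.

In mixed characteristic $(0,p)$, the cone of $p$ on $A_S$ has cohomology $\varinjlim_YH^i(Y,\cO_Y/p)$. By Theorem \ref{thm.inputs}(b), this is $S^+/p$ for $i=0$ and is zero otherwise. So $p$ acts invertibly on the cone of $S^+\to A_S$. It also acts invertibly on the cone of $S^+\to\widehat{S^+}$. As $p\in\fm$, we get $H^i_\fm(A_S)\cong H^i_\fm(S^+)\cong H^i_\fm(\widehat{S^+})$, and Theorem \ref{thm.inputs}(c) applies again.

If $S\supseteq\bQ$, the regular $Y$ are cofinal in $\Alt(S)$ by resolution of singularities \cite{Tem08}. Fix such a $Y$, and let $\widehat S$ be the $\fm$-adic completion. By excellence, $Y\times_S\widehat S$ is regular and $\widehat S$ is equidimensional. By flatness, each component of $Y\times_S\widehat S$ is surjective and generically finite over a component of $\Spec\widehat S$. Base change to $\widehat S$ does not affect local cohomology, so Theorem \ref{thm.inputs}(d) gives $H^i_\fm(G(Y))=0$ for $i<d$. Now take the colimit.
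\end{proof}

\begin{theorem}\label{thm.exist}
Every homomorphism $S\to S'$ of Noetherian domains extends to a ring map $U_S\to U_{S'}$. If $S$ is excellent, then $(U_S)_\fp$ is a BCM $S_\fp$-algebra for every prime $\fp$.
\end{theorem}
\begin{proof}
Let $\overline K$ and $\overline{K'}$ be the chosen algebraic closures. The map $S\to\overline{K'}$ extends to a valuation ring $V$ of $\overline K$ containing $S$ \cite[Theorem 5.21]{AM69}. For $(Y,y)\in\Alt(S)$, properness extends $y$ uniquely to $\Spec V$, and so we get a point $\Spec\overline{K'}\to Y\times_SS'$. The reduced closure $Y'$ of its image is an object of $\Alt(S')$.

By uniqueness of the extension, $Y\mapsto Y'$ is a functor and the projections $Y'\to Y$ are natural. Hence the maps $G(Y)\to G(Y')$ induce a map $A_S\to A_{S'}$ over $S\to S'$. By Lemma \ref{lem.cells}(a), the composite $A_S\to A_{S'}\to C_{S'}$ extends to $C_S$. Taking $H^0$ proves the first claim.

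Now let $S$ be excellent. The map $U_S\to C_S$ is a quasi-isomorphism, so $U_S$ is cohomologically CM by Lemmas \ref{lem.ACM} and \ref{lem.cells}(b). The first claim, applied to $S\to k(\fp)$, gives an $S$-algebra map $U_S\to\overline{k(\fp)}$. Thus $\fp(U_S)_\fp\neq(U_S)_\fp$, and we conclude by Lemma \ref{lem.known}(b).
\end{proof}

\subsection{Minimality}

Each finite piece of $U_R$ is forced by weak functoriality for a single surjection.

\begin{theorem}\label{thm.minimal}
Suppose $R$ is a Noetherian local domain and $D\subseteq U_R$ is a finitely generated $R$-subalgebra. Then there is a morphism $S\twoheadrightarrow R$ in $\cD_R$ such that $D$ has an $R$-algebra map to every BCM $S$-algebra.
\end{theorem}
\begin{proof}
All maps in this proof are maps of cosimplicial $R$-algebras. Recall that $P$ is \emph{finitely presented} if $\Hom(P,-)$ commutes with filtered colimits. Every cosimplicial $R$-algebra is a filtered colimit of finitely presented ones \cite[Chapter 1]{AR94}.

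Call $P$ \emph{realizable} if there exist $Y\in\Alt(R)$ and $\ell\geq0$ such that $P$ maps to $G(W)$ for every $Y$-scheme $W$ with $H^i(W,\cO_W)=0$ for $1\leq i\leq\ell$. Anything that maps to a realizable algebra is realizable. If $P$ is realizable, then so is $P\langle z\rangle$: increase $\ell$ to at least $\deg z$ and use Lemma \ref{lem.cells}(a).

Call $C$ \emph{good} if every finitely presented algebra that maps to $C$ is realizable. Each $G(Y)$ is good, and filtered colimits of good algebras are good. Thus $A_R$ is good.

Suppose that $C$ is good and $z$ is a cocycle of positive degree. Write $C=\varinjlim P_j$ with the $P_j$ finitely presented, hence realizable. After passing to a cofinal system, $z$ comes from compatible cocycles $z_j$ of $P_j$. Then $C\langle z\rangle=\varinjlim P_j\langle z_j\rangle$ is a filtered colimit of realizable algebras, so it is good. By transfinite induction, $C_R$ is good.

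Since $R$ is Noetherian, $D$ is a finitely presented $R$-algebra. It is also finitely presented as a cosimplicial algebra, because $\Hom(D,C)=\Hom(D,H^0(C))$. It maps to $C_R$, so it is realizable, say with data $Y$ and $\ell$. Let $S=S_{\ell+2}$ be the ring built from $Y$ in Section 3, and let $B$ be a BCM $S$-algebra. Lemma \ref{lem.cone} gives a $Y$-scheme $W$ with $H^0(W,\cO_W)=B$ and $H^i(W,\cO_W)=0$ for $1\leq i\leq\ell$. Hence $D$ maps to $G(W)$, that is, to $B$.
\end{proof}

\begin{corollary}\label{cor.main}
Parts {\rm(a)}, {\rm(b)} and {\rm(c)} of the Main Theorem hold.
\end{corollary}
\begin{proof}
(a) For $D$ and $S$ as in Theorem \ref{thm.minimal}, we have maps $D\to B_S\to B_R$. If $h\in I^u$, then $h\in ID$ for some such $D$, and so $h\in IB_R$.

(b) Let $Y$ be the blowup of a nonzero ideal. Then $Y\in\Alt(R)$, so $R\to U_R$ factors in $D(R)$ as $R\to G(Y)\to C_R\simeq U_R$. Likewise $R\to B_R$ factors through $G(Y)$ by Theorem \ref{thm.A}. Apply Proposition \ref{prop.BS}.

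(c) If $R$ is excellent, then so is every object of $\cD_R$. By Theorem \ref{thm.exist}, $S\mapsto U_S$ is then a weakly functorial BCM assignment on $\cD_R$.
\end{proof}

\section{Applications and further thoughts}

\begin{corollary}\label{cor.closure}
Let $S$ be a Noetherian domain.
\begin{enumerate}[\rm(a)]
\item The closure operation $I\mapsto I^u$ is persistent under all maps of Noetherian domains and commutes with localization. If $J$ has $n$ generators, then $\overline{J^{n+\lambda-1}}\subseteq(J^\lambda)^u$.
\item If $S$ is excellent and local, with system of parameters $f_1,\dots,f_d$, then $(f_1,\dots,f_i)^u:f_{i+1}=(f_1,\dots,f_i)^u$ for $i<d$. If $S$ is excellent and regular, then $I^u=I$ for all $I$.
\item In characteristic $p>0$ we have $I^u=IS^+\cap S$. If $S$ is excellent and local of mixed characteristic $(0,p)$, then
\[
IS^+\cap S\subseteq I^u\subseteq I\widehat{S^+}\cap S,
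\]
with equalities when $p\in\sqrt I$.
\item Let $(S,\fm)\supseteq\bQ$ be excellent and local, with system of parameters $f_1,\dots,f_d$ and projective resolution of singularities $Y$. Then $h\in(f_1,\dots,f_d)^u$ if and only if the class $[h/f_1\cdots f_d]\in H^d_\fm(S)$ maps to zero in $H^d_\fm(\RG(Y,\cO_Y))$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Persistence follows from Theorem \ref{thm.exist}. The last claim follows from Proposition \ref{prop.BS}, exactly as in Corollary \ref{cor.main}. For localization, note that $\Sigma^{-1}C_S$ is an acyclic cell extension of $\Sigma^{-1}A_S$. By \eqref{eq.localize} and Lemma \ref{lem.cells}(c), the algebra
\[
E=\Sigma^{-1}C_S\otimes_{\Sigma^{-1}A_S}A_{\Sigma^{-1}S}
\]
is acyclic with $H^0(E)=\Sigma^{-1}U_S$. So Lemma \ref{lem.cells}(a) gives a $\Sigma^{-1}S$-algebra map $U_{\Sigma^{-1}S}\to\Sigma^{-1}U_S$. Theorem \ref{thm.exist} gives one in the other direction. Hence $(\Sigma^{-1}I)^u=\Sigma^{-1}(I^u)$.

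(b) This follows from Theorem \ref{thm.exist}, since a BCM algebra over a regular local ring is faithfully flat.

(c) We know that $U_S$ is an $S^+$-algebra, equal to $S^+$ in characteristic $p$. For the upper bound, apply the Main Theorem to the assignment of $p$-adically completed absolute integral closures. The equalities hold because $S^+/p^e=\widehat{S^+}/p^e$ for all $e$.

(d) As the $f_i$ form a regular sequence on $U_S$, the map $U_S/(f_1,\dots,f_d)U_S\to H^d_\fm(U_S)$ is injective. So it suffices to show that both maps $H^d_\fm(G(Y))\to H^d_\fm(A_S)\to H^d_\fm(C_S)$ are injective. The second is injective by Lemma \ref{lem.cells}(b). For the first, $\cO_Y\to\mathbf Rg_*\cO_{Y'}$ splits for every $g\colon Y'\to Y$ in $\Alt(S)$, because regular excellent $\bQ$-schemes are derived splinters \cite{Kov00,Bha12,Mur21}.
\end{proof}

The following ring is familiar from Watanabe's work on $F$-purity \cite{Wat88}. It shows that the Main Theorem gives containments which factorizations in $D(R)$ do not.

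\begin{example}\label{ex.rational}
Let $T=\bC[x,y,z]/(x^3+y^3+z^3)$. Let $\bZ/3$ act by fixing $x$ and multiplying $y$ and $z$ by a primitive cube root of unity. The invariant ring is $R=V\oplus Vx\oplus Vx^2$, where $V=\bC[y^3,y^2z,yz^2,z^3]$. It is a normal graded domain of dimension two. Since $H^2_{V_{>0}}(V)$ lives in degrees $\leq-3$, the top local cohomology of $R$ lives in negative degrees. So $R$ has rational singularities \cite{Wat83}.

Localize $R$ and $T$ at their homogeneous maximal ideals. Then $R\to\RG(Y,\cO_Y)$ splits for every proper surjective $Y\to\Spec R$ \cite{Kov00,Bha12}. In particular, $B=R$ is a BCM algebra that satisfies \eqref{eq.BS} and admits all the factorizations of \cite{Sch26}.

Embed $T$ in $R^+$. A blowup $Y$ of $\Spec T$ is an object of $\Alt(R)$, and $G(Y)\to C_R$ is $T$-linear. So Proposition \ref{prop.BS} applies to the $T$-algebra $U_R$, and it gives $x^2\in\overline{(y,z)^2}\subseteq(y,z)U_R$. Multiplying by $y^2z$, we find that
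\[
x^2y^2z\in I^u\qquad\text{for }I=(y^3,yz^2)R.
\]
But $x^2y^2z\notin IT$, since $1,x,x^2$ is a basis of $T$ over $\bC[y,z]_{(y,z)}$ and $y^2z\notin(y^3,yz^2)$ there. Hence $IB_R\cap R\neq I$ for every weakly functorial BCM assignment.
\end{example}

\begin{remark}[Which algebras occur]
We do not claim that all of $U_R$ maps to $B_R$. It does map to an ultrapower of $B_R$. To see this, choose a map $D\to B_R$ for each finitely generated subalgebra $D\subseteq U_R$, and take an ultrafilter on the set of these subalgebras that contains each set $\{D'\mid D'\supseteq D\}$.

Conversely, let $R$ be excellent and let $B$ be a BCM $R$-algebra receiving an $R$-algebra map from $U_R$. Put $B_S=B$ if $R\to S$ is an isomorphism, and $B_S=U_S$ otherwise. This assignment is weakly functorial, because every morphism out of $R$ in $\cD_R$ is an isomorphism. So, up to ultrapowers, the algebras to which the main theorem of \cite{RS24} applies are exactly the BCM $U_R$-algebras.
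\end{remark}

\begin{remark}
In mixed characteristic, we do not know whether $I^u=I\widehat{R^+}\cap R$ when $p\notin\sqrt I$. By the Main Theorem, this equality for all $I$ would say that $\widehat{R^+}$ gives the smallest weakly functorial BCM closure, as $R^+$ does in characteristic $p>0$.
\end{remark}

\end{document}
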